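\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\pe}{\mathrel{+}=}

\title{A counterexample to the $C^2$ closing lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We prove that the closing lemma is false in class $C^2$. More precisely, for every finite $r\geq2$, every closed manifold of large enough dimension carries a $C^r$ diffeomorphism with a recurrent point near which no $C^2$-small perturbation has a periodic point. The example is a self-similar system which measures, at every scale, the perturbation applied to it.
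\end{abstract}

\section*{Introduction}

\subsection{Some motivations}

C.~Pugh~\cite{Pu} proved that a recurrent point of a diffeomorphism can be made periodic by a $C^1$-small perturbation. Whether the perturbation can be $C^r$-small, $r\geq 2$, is the tenth problem in S.~Smale's list~\cite{Sm}.

B\'eguin, Crovisier and Le~Roux~\cite{BCL} meet this problem in their study of pseudo-rotations. They show that a conservative homeomorphism of the open annulus, isotopic to the identity, acquires a periodic orbit when it is composed with suitable arbitrarily small rotations. They also recall that this can fail without an invariant area~\cite{HT}, and that for $r\geq2$ no general way of creating even one periodic orbit is known~\cite{He2}.

Positive results in high regularity usually rest on a quantity that the perturbation moves monotonically: the mean rotation number in~\cite{BCL}, spectral invariants in the theorem of Asaoka and Irie on Hamiltonian surface diffeomorphisms~\cite{AI}, the position along a one-dimensional center direction in the theorem of Gan and Shi~\cite{GS}. The classical negative results, which are the closest to ours, restrict the perturbations. Gutierrez~\cite{Gu} constructed a flow on the punctured torus with a recurrent point that cannot be closed by $C^2$-small perturbations supported near that point. Herman~\cite{He1} found Hamiltonian flows for which closing fails under Hamiltonian perturbations of high regularity.

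\subsection{The non-closing theorem}

In our main result, the only condition on the perturbation is to be $C^2$-small.

\begin{theo}[Non-closing theorem]\label{t.main}
For every integer $r\geq2$ there is an integer $D$ with the following property. On every closed manifold $M$ of dimension at least $D$, there are a $C^r$ diffeomorphism $f$, an open set $O$ containing a recurrent point of $f$, and a neighbourhood $\mathcal U$ of $f$ in $\mathrm{Diff}^2(M)$, such that no $g\in\mathcal U$ has a periodic point in $O$.
\end{theo}

By taking suspensions, one gets the same conclusion for flows.

\begin{coro}
For every finite $r\geq2$, the $C^r$ closing lemma is false, both for diffeomorphisms and for non-singular vector fields on closed manifolds.
\end{coro}

In particular, the general statement announced in the title of~\cite{Gao} cannot hold. Our dimension $D$ is enormous and depends on $r$, and $f$ is neither $C^\infty$ nor conservative. A perturbation may destroy the recurrence in $O$, so we make no claim about generic diffeomorphisms, nor about the question from~\cite{He2} recalled above.

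\subsection{Idea of the proof}

A horseshoe allows us to compose finitely many maps $f_a$ of a Euclidean space in an arbitrary order. Two coordinates record the letters $a$, and force the itinerary of a periodic orbit to be a concatenation of certain words $\sigma(a)$. After rescaling, the word $\sigma(a)$ acts as the letter $a$. If this can be repeated for ever, there is no periodic orbit.

Rescaling amplifies a perturbation. For this reason $\sigma(a)$ contains \emph{experiments}, which magnify the errors of the letters, and \emph{guards}, which no periodic orbit can pass unless the outcome is small. A periodic orbit thus certifies that the errors are small enough for the next rescaling.

The class $C^2$ is critical for this scheme. The guards need a quadratic term, and a rescaling that preserves this term also preserves its $C^2$ error. Moreover, the coordinates that receive the measurements become too irregular to be measured in turn. We deal with the first point by reproducing the quadratic term through a combination whose total weight is almost $1$, and by using guards that tolerate a fixed relative error. For the second, the spoiled coordinates enter a queue $W_1,\dots,W_L$. They advance by one place at each rescaling, while their second derivatives decay, and are used again only when they leave the queue.

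Several ideas are borrowed. Self-simulation comes from G\'acs~\cite{Ga} and from Durand, Romashchenko and Shen~\cite{DRS}. Testing maps through the relations they should satisfy is in the spirit of~\cite{BLR}, and computing with registers of unknown content goes back to~\cite{BC}. The use of anisotropic rescalings to recover polynomial maps appears in~\cite{Tu}.

\section{Preliminaries (I): the model}

\subsection{Coordinates and scales}

Put $L=2000$ and $N=10^4$. Let $k\geq2$ be an integer, chosen in section~\ref{s.orbit} in terms of $r$, and let $m=2^k$. We use the sup norm on $\RR^{D-3}$, whose coordinates are divided into
\begin{itemize}
\item the \emph{control} $(h,c)$ and the \emph{buffer} $b=(b_1,b_2)$;
\item blocks $W_1,\dots,W_L$, with union $W$, of sizes $|W_1|=20+2k$, $|W_2|=6|W_1|+2$, and $|W_{j+1}|=6|W_j|$ for $j\geq2$;
\item the \emph{core}, made of twenty \emph{spare} coordinates $p_1,\dots,p_{20}$, two \emph{flag} sets $Z^1,Z^2$ of size $k$, five copies $U_1,\dots,U_5$ of $W$, and a \emph{reserve} of size $7|W|$.
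\end{itemize}
The coordinates other than $h,c$ form the \emph{payload} $p$. We fix two coordinates $w=(w_1,w_2)$ of $W_1$ and let $S$ be the involution exchanging $b$ and $w$. The \emph{class} of a coordinate is $j$ for $W_j$, $1$ for the buffer, and $L$ for the core and the control.

The model depends on positive \emph{parameters} $\tau,\ell,\mu,\la_1,\dots,\la_N$. For a large integer $K$ we put $\la=\la_1$ and
\[
\ka=\la^K,\quad \theta=\ka^{100},\quad s=\ka^{106},\quad \eps=\ka^{1200},
\]
\[
d_j=\ka^{j+4},\quad \delta=d_L,\quad \rho_j=\min(1,d_j/\theta).
\]

\subsection{Letters}

The \emph{elementary maps} of the payload are the identity, the transpositions $(1\,i)$ of $p_1$ with a coordinate of the core or of $W$, the cyclic shift $X\colon W\to U_1\to\dots\to U_5\to W$, and the following maps, which change only $p_1$:
\[
F\colon -p_1,\quad D_\omega\colon \omega p_1,\quad T_\omega\colon p_1+\omega,\quad H\colon p_1+p_2,\quad Q\colon p_1+p_2^2 .
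\]
For $D_\omega$, the symbol $\omega$ is one of $2,\mu,\la_1,\dots,\la_N$ or their inverses. For $T_\omega$ it is one of $1,\tau,\ell$.

An \emph{ordinary letter} has a label, a source and a target in $\{0,1,2\}$, and an elementary map, called its \emph{type}. Here is the list.
\begin{itemize}
\item For each elementary map $E$, one \emph{plain} letter $0\to0$ of type $E$, with its own label. It is denoted by $E$, or by $I$ if $E=\id$.
\item For each $E$, three letters with label $\mathrm{slot}_E$: a letter $1\to1$ of type $E$, and letters $0\to0$, $2\to2$ of type $\id$.
\item Letters $0\to0$, $0\to1$, $1\to2$, $2\to2$ with label $\mathrm{sep}$, and a letter $2\to0$ with label $\mathrm{end}$, all of type $\id$.
\end{itemize}
Number the labels $1,\dots,n_0$, and let $B\geq5(n_0+1)$ be a power of $2$. For an ordinary letter $a$ of type $E$, put
\[
\pi_a=5\,\mathrm{label}(a)+\mathrm{target}(a)-B\,\mathrm{source}(a),\qquad A_a(h,c,p)=(Bh+\pi_a,\;c+1,\;Ep).
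\]
There is one more letter, $R$. The map $A_R$ changes only four coordinates:
\[
(h,c,p_3,p_4)\longmapsto\Big(\ka^{10}p_3,\ \ka^{10}p_4,\ \frac{h-\tau}{\mu\ka^{10}},\ \frac{c-\ell}{\ka^{10}}\Big).
\]
The \emph{model map} of a letter $a$ is $f_a=A_a\circ S$.

Words are read from left to right. The word $IE$ acts on the payload as $E$, and $EI$ acts as $SES$. Hence words of plain letters realize all permutations of the payload, the elementary maps in any payload coordinates, and their inverses. We write $T=T_1$ and $\bar T_\omega=FT_\omega F$. A \emph{register} is the content of a coordinate, followed through the permutations of a word and named after its initial position. The \emph{value} of a word of ordinary letters is the image of $h=0$.

\subsection{Guards}

For core coordinates $z\neq x$, let $[z\pe x^2/\theta]$ be the word that brings $z,x$ to the positions $1,2$, multiplies $p_1$ by $\theta$, applies $Q$, divides $p_1$ by $\theta$, and puts the registers back. Given $Z^i=\{z_1,\dots,z_k\}$ and a core coordinate $x\notin Z^i$, put $Y_j=[z_{j+1}\pe z_j^2/\theta]$ and
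\[
P_1=[z_1\pe x^2/\theta],\qquad P_{j+1}=P_j\,Y_j\,P_j^{-2}\,Y_j\,P_j\,Y_j^{-2}.
\]
Since $(z+y)^2+(z-y)^2-2z^2=2y^2$, the only effect of $P_j$ on the payload is to add $a_j\theta(x/\theta)^{2^j}$ to $z_j$, with $a_j\geq1$. The \emph{half-guard} $G^i$ is the concatenation of the words $P_k$ over all core coordinates $x\notin Z^i$, called its \emph{inputs}. The \emph{guard} is $G=G^1G^2$.

\subsection{Experiments}

The \emph{nominal} trajectory is the trajectory of the model which is at the origin just after $R$. An \emph{experiment} is a word $V$ of one of the two kinds below, started with nominal payload $0$. It ends with a \emph{clearing word} of plain letters, which moves nothing into or out of the core, returns the flag registers to their places, and brings the nominal core back to $0$. We denote by $V^{-1}$ a plain word that undoes the payload maps of $V$ one after the other. Each experiment has a \emph{lever} $p$, which is $0$ or a signed basis vector $\pm e_i$ of the payload.

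A \emph{probe} of an ordinary letter $a$ consists of a translation, the word $XXaXX$, and a clearing word. The translation is such that the nominal payload just before $a$ is the lever. We use all ordinary letters and all levers.

A \emph{test} has a \emph{middle word} $v$ and a lever with $p_1=0$. It consists of:
\begin{enumerate}
\item a permutation, which puts spare registers in the positions $1,2$ and in the (at most ten) positions named by the transpositions of $v$;
\item a translation, such that the nominal payload just before $v$ is the lever;
\item letters $D_\la$ which multiply the register in position $1$, called the \emph{gauge}, by $\rho_j$;
\item the word $v$, which returns the gauge to position $1$;
\item letters $D_{1/\la}$ which divide the gauge by $\rho_j$, and a clearing word.
\end{enumerate}
Here $j$, the \emph{order} of the test, is the smallest class visited by the gauge. In a \emph{double test}, the register in position $2$ is also multiplied by $\rho_j$ before step 2, and is divided by $\rho_j$ at the very end. Double tests have order $L$, and both registers stay in the core. The middle words are the finitely many words named in the proof of proposition~\ref{p.calib}. Their list does not depend on $K$ or on the parameters. We use all levers for which the nominal gauge vanishes after $v$.

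Thanks to step 1, we can choose all the auxiliary words so that the following rules hold.
\begin{itemize}
\item Flag and reserve registers stay in the core. A register from $W_j$, or from one of its five copies, never enters a coordinate of class less than $j$.
\item Registers that are not spare are only permuted, flipped and translated by integers. Flag registers are returned unchanged.
\item The two neighbours of a non-plain letter are plain.
\end{itemize}

\subsection{Gates and the words $\sigma(a)$}

The coordinates of the next scale are marked with a prime. The new buffer $b'$ corresponds to the control. The block $W_1'$ consists of the spare and flag coordinates, with $w'=(p_3,p_4)$. For $j<L$, the block $W'_{j+1}$ consists of $W_j$ and its five copies, together with $b$ if $j=1$. The remaining coordinates form the new control and the new core. We take the new control, spares, flags and $U_i'$ inside the reserve. Each old payload coordinate is $s$ times the corresponding new coordinate. The new parameters are $\tau,\ell,\mu$ and
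\begin{equation}\label{e.param}
(\la_1',\dots,\la_N')=(\la_2,\dots,\la_N,\la_1^2).
\end{equation}

The \emph{gate} of a letter $a$ is a plain word of even length whose payload map is $A'_a$ in the new coordinates. It is built from the following pieces.
\begin{itemize}
\item Permutations, flips, scalings and $H$ are performed directly. A register visits $W_j$ only if it starts or ends there, counting $b$ as part of $W_1$.
\item A translation $x\pe s\omega$ is the commutator of $x\pe sy$ and $y\pe\omega$, where $y$ is the first spare register. The shear $x\pe sy$ is obtained by conjugating $H$ with the multiplication of $y$ by $s$.
\item For $Q$, we first multiply the register $p_1'$ by $2s/\ka^2$. We then apply $Q,Q,Q^{-1},Q^{-1}$, with the register $p_2'$ temporarily multiplied by $1/\ka$, $-1/\ka$, $\la/\ka$, $-\la/\ka$ respectively. Finally we divide $p_1'$ by $2s/\ka^2$.
\end{itemize}
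The last word adds $(1-\la^2)p_2'^2$ to $p_1'$, instead of $p_2'^2$. This is the only discrepancy.

Consider the following sequence of labels: for each letter $a$, the labels $\mathrm{sep}$, $\mathrm{slot}_{\id}$, and then the slots spelling the gate of $a$; at the end, $\mathrm{sep}$ and $\mathrm{end}$. The paths from $0$ to $0$ with these labels correspond to the letters: the path $\Gamma_a$ runs through the gate of $a$ in state $1$ and skips the other gates. We define
\[
\sigma(a)=\underbrace{R\,I\,G\,\prod_V\big(V\,G\,V^{-1}\,G\big)}_{\text{common part}}\ \underbrace{I^{10}\,\Gamma_a\,I^{10}}_{\text{selector}} .
\]
Each experiment appears three times in the product. By inserting pairs $II$ at the beginning of the experiments, we arrange that the three nominal values of $(h,c)$ are not collinear. This is possible because $h$ grows exponentially and $c$ linearly.

After deleting $R$, all the words $\sigma(a)$ have the same length $\ell_0$ and the same value $\tau_0$. Put $\mu_0=B^{\ell_0}$. The parameters enter the words only as symbols, so there is no circularity in choosing $(\tau,\ell,\mu)$ near $(\tau_0,\ell_0,\mu_0)$.

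\begin{lemm}\label{l.text}
If a word $v$ of ordinary letters has length $\ell_0$ and value $\tau_0$, then $Rv$ is one of the words $\sigma(a)$.
\end{lemm}

\begin{proof}
Call \emph{jump} the difference between the target of a letter and the source of the next one, with state $0$ before and after the word. The value has an expansion in base $B$ with digits $5\,\mathrm{label}+\mathrm{jump}$, preceded by the initial jump. Two such digits differ by less than $B$, and two jumps by less than $5$. So the value determines the labels and the jumps. These determine the plain letters and the isolated non-plain ones. In the selector the jumps vanish, so we get a path $\Gamma_a$.
\end{proof}

After $j$ ordinary letters of $\sigma(a)$, the \emph{reduced coordinates} are the deviations from the nominal trajectory, those of $h$ and $c$ being divided by $\ka^{10}B^j$ and $\ka^{10}$. Just before $R$, we measure deviations from $(\tau_0,\ell_0,0)$ and take $j=\ell_0$. The new coordinates, including $b'$, are the reduced ones divided by $s$. The word $RI$ exchanges $b'$ and $w'$. Hence:

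\medskip\noindent
$(\ast)$ \emph{If $(\tau,\ell,\mu)=(\tau_0,\ell_0,\mu_0)$ and the increments produced by the guards are omitted, then $\sigma(a)$ acts in the new coordinates as $f_a'$, the coefficient of $Q$ being multiplied by $1-\la^2$.}

\section{Preliminaries (II): near-orbits}

Fix a small $\beta_*>0$ depending only on $k$, and a small $\la_0>0$. The parameters and a number $\beta\geq0$ are \emph{admissible at level $n$} if
\[
|2^{-(n+i-1)/N}\log\la_i-\log\la_0|\leq1,\quad |\tau-\tau_0|,|\ell-\ell_0|,|\mu-\mu_0|\leq\tfrac14,\quad\beta\leq\beta_* .
\]
For $\la_0$ small, \eqref{e.param} then gives
\begin{equation}\label{e.slow}
\ka^{e+1/4}\leq\ka'^{\,e}\leq\ka^e\qquad(0\leq e\leq L+4).
\end{equation}

We write $x\les y$ if $|x|\leq C\la^{-C'}y$, where $C$ and $C'$ depend neither on $\la_0$, nor on the level, nor on the orbit under study, and $C'$ \emph{does not depend on $K$}. Finitely many such estimates occur. We choose $K$ large, and then $\la_0$ small, so that all the factors $C\la^{-C'}$ are less than $\ka^{-1/20}$. The number of experiments does not depend on $K$.

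For a letter $a$ and a coordinate $i$, put $d(a,i)=d_j$, where $j$ is the class of $i$ or, if the type of $a$ is a permutation, the smaller of the classes of $i$ and of its image. We say that $i$ is \emph{interior} for $a$ if it is a control or core coordinate which $A_a$ does not send into $W$. Let $\BB$ be the ball of radius $1/\ka$, and let $|x|_*$ be the norm of $x$ with the buffer omitted.

A \emph{near-orbit} of period $P$ consists of $P$-periodic sequences of letters $a_t$, of points $x_t$, and of $C^2$ maps $g_t$ defined on $\BB$, such that $x_{t+1}=g_t(x_t)$ whenever $x_t\in\BB$. The points must satisfy the following conditions.
\begin{itemize}
\item[(P1)] The core coordinates of $x_t$ are at most $\ka^{-7}$ in absolute value.
\item[(P2)] $x_{t+1}=A_{a_t}(Sx_t+e_t)$, with $|e_t^i|\leq\ka^4$ for $i\in b$ and $|e_t^i|\leq\eps$ for interior $i$. For type $Q$ and $i=1$, the bound is $\eps+\beta p_2^2$ instead.
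\item[(P3)] If $a_t=X$, then $|x_{t+1}^W-x_t^{U_5}|\leq\ka^4(1+|x_{t+1}|_*)$.
\item[(P4)] If $a_t=a_{t'}$ is ordinary and the cores of $x_t,x_{t'}$ have norm at most $\ka^{-1/10}$, then $|x_t-x_{t'}|\leq\ka^{-1/2}(1+|x_{t+1}-x_{t'+1}|)$.
\end{itemize}
The maps must have the form $g_t=A_{a_t}\circ(S+E_t)$. For type $Q$, the map $Q$ in $A_{a_t}$ is replaced by a map $x\mapsto x+u_t(x)v_t$, applied before the update of the control, where $u_t$ is a function and $v_t$ a vector. We require:
\begin{itemize}
\item[(F1)] $|D^2E_t^i|\leq d(a_t,i)$ for all $i$, and $\|E_t^i\|_{C^1}\leq\eps$ for interior $i$.
\item[(F2)] If $a_{t'}=I$, then $|D(E_t^i-E_{t'}^i)|\leq d(a_t,i)/\ka^3$. If also $d(a_t,i)=\delta$, then $|E_t^i-E_{t'}^i|\leq\delta/s^2$. For $a_t=R$, the components $h,c,p_3,p_4$ are exempt, and the derivatives with respect to $h,c$ are allowed an extra factor $\ka^{-10}$.
\item[(F3)] For type $Q$, $v_t^1=1$ and $|v_t^i|\leq\min(\ka^4,d(a_t,i)/\ka^2)$ for $i\neq1$. On the image of $S+E_t$, we have $|\partial_2^2u_t-2|\leq\beta$, the other second derivatives of $u_t$ are at most $\delta/\ka^3$, and
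\[
|u_t-p_2^2|\leq\beta p_2^2+\eps,\quad|\partial_2u_t-2p_2|\leq\beta|p_2|+\eps,\quad|\partial_iu_t|\leq\eps\ \ (i\neq2).
\]
\item[(F4)] If $j\geq1$ and $a_{t+i}=a_{t'+i}$ for $|i|<j$, then $|g_t-g_{t'}|\leq\delta^{3j}$.
\end{itemize}
The errors in the directions of $W$ are not assumed to be small.

\begin{theo}[Renormalization]\label{t.renorm}
A near-orbit of period $P$ with admissible parameters gives rise to a near-orbit of period $P/(\ell_0+1)$, with $\beta'=\beta+6\la^2$. Its parameters are obtained by a relative change of size $\les\eps$, followed by~\eqref{e.param}. Here we assume that the admissibility inequalities leave room for these changes.
\end{theo}

The changes are summable over the levels, and their sum tends to $0$ with $\la_0$. A period cannot be divided by $\ell_0+1$ indefinitely. Call \emph{exact at level $n$} the parameters $\tau_0,\ell_0,\mu_0$ and $\la_i=\la_0^{2^{(n+i-1)/N}}$. We get:

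\begin{coro}\label{c.none}
There is no near-orbit with $\beta=0$ and with the exact parameters of level $0$.
\end{coro}

\section{Proof of the renormalization theorem}

We first identify the itinerary and bound the core. The probes then locate the orbit in the directions of $W$. This allows us to read the tests, which show that the letters are much more accurate than was assumed. Finally we estimate the words $\sigma(a)$ in the new coordinates.

Unless otherwise stated, maps are estimated on balls of radius $\les1$. By (F4) and interpolation, two occurrences of a letter differ there by $\les\delta$ in $C^1$.

\subsection{The itinerary and the core}

\begin{lemm}\label{l.core}
Assume (P1) and (P2). Then the itinerary is a concatenation of words $\sigma(a)$, and the control is within $\les\ka^3$ of its nominal value. At both ends of every half-guard, the core has norm at most $2\theta$.
\end{lemm}

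\begin{proof}
An ordinary letter increases $c$, so $R$ occurs. Just after $R$ we have $|h|,|c|\leq2\ka^3$. Just before $R$, the differences $h-\tau$ and $c-\ell$ are $\les\ka^3$, by (P1) at the next time. Hence the word between two consecutive letters $R$ has length $\ell_0$ and value $\tau_0$, and lemma~\ref{l.text} applies.

Let $\theta M$ be the largest norm of the core at the ends of the half-guards. Assume $M\geq1$, and take $\theta$ as unit. A word $[z\pe x^2/\theta]$ adds $x^2(1+O(\beta_*))+O(\beta_*)$ to $z$, and changes the other core coordinates by $\les\eps/\theta$. By induction on $j$, as long as $z_i=O(M^{2^i})$, the word $P_j^{\pm1}$ changes $z_j$ by $\pm a_jx^{2^j}+O(\beta_*M^{2^j})$, and $z_i$ by $O(\beta_*M^{2^i})$ for $i<j$. The constants depend only on $k$.

Between two guards, the flag registers are either left in place or permuted inside the core with reserve registers that are not otherwise modified. So every core value at an end of a half-guard is, up to a negligible error, an input of that half-guard or of an adjacent one. Some half-guard therefore has an input close to $\pm M$, and increases $z_k$ by at least $M^m/2-O(\beta_*M^m)\geq M^m/4$. This is at most $2M$, so $M\leq2$.
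\end{proof}

\subsection{The probes}

We say that a point is \emph{on track} if its payload is within $\les\ka^4$ of the nominal one. We allow an additional error $O(\beta_*)$ in the target of a letter of type $Q$, until that letter has been undone.

\begin{lemm}\label{l.probe}
\emph{(i)} Assume (P1)--(P3). In a probe, the point reached after two consecutive letters $X$ of $XXaXX$ is on track.

\emph{(ii)} For every ordinary letter, $\|E_t\|_{C^1}\les\ka^4$.

\emph{(iii)} From the end of $R$ to the beginning of the selector, we have $|x_t|\les1$, and the orbit is on track.
\end{lemm}

\begin{proof}
(i) Consider the registers moved by $XXaXX$. Those that the letters $X$ insert into $W$ have stayed in the core since the previous guard, so they are within $\les\theta$ of their nominal values. The same holds for those extracted from $W$ during the probe, since they stay in the core until the next guard. This locates the core. Then (P3) locates $W$ after each letter $X$, and (P2) locates $b$ one step later.

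(ii) For $a=X$, item (i) gives the points just before and just after $a$. So $E_t\les\ka^4$ at points that are close to a fixed affinely spanning set. By (F1),
\begin{equation}\label{e.rough}
E_t(x)\les\ka^4(1+|x|^2)\quad\text{on }\BB .
\end{equation}

Whenever an ordinary letter satisfies \eqref{e.rough}, we can step backwards through it. Indeed, suppose that $x_{t+1}$ and the core of $x_t$ are $\les1$. Comparing by (P4) with an occurrence in a probe, we get $|x_t|\les\ka^{-1/2}$. Applying \eqref{e.rough} twice gives first $|x_t|\les1$, and then an error $\les\ka^4$ in $b$ and $W$.

For an arbitrary letter $a$, we step backwards through the last two letters $X$ of its probes. This locates the point just after $a$. As before, \eqref{e.rough} and (ii) follow, using $|v_t^i|\leq\ka^4$ for type $Q$.

(iii) Start from the first probe, and step backwards to the end of $R$ and forwards to the selector. The only errors that are strongly amplified are those of a contracted register during its expansion. This takes place in the core, so the register is controlled backwards from the next guard by (P2). Inside a guard, the core is controlled by the proof of lemma~\ref{l.core}.
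\end{proof}

\subsection{The tests}

\begin{prop}[Calibration]\label{p.calib}
There are a relative change $\les\eps$ of the parameters and a change of coordinates $\psi$ such that, in the new coordinates, the following holds for every ordinary letter $a$.
\begin{enumerate}
\item The error in the payload component $i$ is $\les d(a,i)$ in $C^1$, and its second derivatives are $\les d(a,i)/\ka^3$.
\item The exception is the first component for type $Q$, which equals $p_1+U$. Here $|\partial_2^2U-2|\leq\beta+\la^2$. The other second derivatives of $U$, and $\partial_iU$ for $i\neq2$, are $\les\delta/\ka^3$. Both $U$ and $\partial_2U$ are $\les\eps$ at $p_2=0$.
\end{enumerate}
The map $\psi$ fixes $h$ and $c$. It is composed of affine maps and of the multiplication of the payload by $1-\gamma c$, with $\gamma\les\delta/\ka^3$. It is $\les\eps$ from the identity in the core components and $\les\ka^4$ from it in the others. If $i$ has class $j$, the derivatives of $\psi^i$ with respect to the other coordinates are $\les d_j/\ka^3$.
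\end{prop}

\begin{proof}
Until step 5 we leave type $Q$ aside. By (F1), each error is affine up to $\les d(a,i)$ in $C^1$. Products of two errors of size $\eps$ are negligible, since $\eps^2\leq\delta$. In the tests with a given middle word, the orbit is within $\les\ka^3$ of nominal points that affinely span $\{p_1=0\}$. At both ends of a test, the gauge is $\les\theta$.

\smallskip\noindent\emph{Step 1: a first bound on the derivatives.}
Let $E$ be the affine part of the error of $I$. By (F2), the errors of $D_\la^{\pm1}$ and of the core transpositions agree with $E$ in the core components, up to constants and to terms $\les\delta/\ka^3$.

Consider the tests with empty middle word. If $x$ is the point between contraction and expansion, the bound on the gauge gives
\[
E^1(x)+\sum_{n\neq0}\la^{|n|}E^1(x^{(n)})+\mathrm{const}\les\delta/\ka^3,
\]
where the $x^{(n)}$ are the neighbouring points of the orbit, and the constant is the same for all these tests. We may set $p_1=0$ in this formula. Let $e=\max_{i\neq1}|\partial_iE^1|$. Replacing the points by the nominal ones costs $\les\ka^3e$, and the sum then has gradient $O(\la e)$ in $x$. Hence $e\les\delta/\ka^3$.

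The middle words $(1\,i)(1\,i)$ give in the same way $\partial_{i'}E^i\les\delta/\ka^3$, for $i$ in the core and $i'\neq i$.

\smallskip\noindent\emph{Step 2: the coordinates.}
Let $\gamma$ be the coefficient of $c$ in the first component of the error of $T$, and multiply the payload by $1-\gamma c$. Homotheties commute with linear maps, so the errors are still affine to the same precision. That of $T$ no longer depends on $c$.

Next we add to $p_1$ an affine function of the other coordinates, so that $D_\la$ preserves $\{p_1=0\}$ up to $\les\delta$. This is possible because its model has eigenvalues $B,\pm1$ on the other coordinates. The letter $D_{1/\la}$ also has a hyperplane that is invariant up to $\les\delta$.

For each payload coordinate $i$, let $\iota_i$ and $\bar\iota_i$ be words that carry the gauge to $i$ and back. They are empty for $i=1$, and otherwise equal to $(1\,i)$, except that
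\[
\bar\iota_{w_n}=I\,(1\,w_n),\qquad\iota_{b_n}=(1\,w_n)\,I,\qquad\bar\iota_{b_n}=(1\,w_n).
\]
For $i\neq1$, we add an affine function to $p_i$ so that the error with which $\iota_i$ copies $p_1$ to $p_i$ has no affine part.

The stated bounds on $\psi$ follow from step 1, (F2) and lemma~\ref{l.probe}(ii). Through $\psi$, the errors of the other components, which are $\les\ka^4$, affect a component of class $j$ only by $\les\ka d_j$.

In a test of order $j$, the point just before the middle word lies within $\les d_j$ of the invariant hyperplane of $D_\la$, and the point just after it lies within $\les d_j$ of that of $D_{1/\la}$. The empty middle word shows that the two hyperplanes agree up to $\les\delta$. Therefore \emph{in every test of order $j$, the gauge is $\les d_j$ at both ends of the middle word.} In steps 3 and 4, equalities hold to this precision.

\smallskip\noindent\emph{Step 3: the gauge at zero.}
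The middle word $\iota_i\bar\iota_i$ shows that the error of $\bar\iota_i$ on the gauge vanishes on $\{p_i=0\}$. If $f_a$ copies a coordinate $i$ to $i'$, the middle word $\iota_i\,a\,\bar\iota_{i'}$ then shows that the error of this copy is a multiple of $p_i$.

Taking a single letter of type $F$ or $D_\omega$ as middle word, we see that its first component is a multiple of $p_1$. A double test shows that the first component of a letter of type $H$ is a linear form in $p_1,p_2$.

\smallskip\noindent\emph{Step 4: translations and multipliers.}
Let $a$ have type $T_\omega$, and let $\alpha$ be the error of its first component on $\{p_1=0\}$. Use the middle words $a\,v\,F\,a\,F$, where $v$ is empty, or $II$, or an even word which flips one other payload coordinate and keeps the gauge in the core. By step 3, the difference of the values of $\alpha$ at the two letters $a$ is constant for each $v$. So $\alpha$ depends only on $c$.

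In particular $T$ acts on the gauge by a fixed affine map. After a homothety of the payload, it sends $0$ to $1$. The test $T\bar T$ shows that $\bar T$ sends $1$ to $0$. The middle word $Tv\bar T$ then shows that a word $v$ which fixes $0$, and has nominal multiplier $1$, has multiplier exactly $1$. We apply this to the words $\iota_i\bar\iota_i$ and $\iota_ia\bar\iota_{i'}$, to the letters of type $H$ (in a double test), and to each letter of type $F$ or $D_\omega$ followed by its plain inverse. Thus all copies and flips are exact, and scalings of the same type have the same multiplier. The word $TD_2\bar T\bar T$ shows that this multiplier is $2$ for $D_2$. The other multipliers define the modified $\mu$ and $\la_i$.

Returning to $a\,v\,F\,a\,F$, the comparison of $v=II$ with the empty word shows that $\alpha$ is constant, and then that $a$ has multiplier $1$. The word $a\bar T_\omega$ shows that letters of the same type translate by the same amount. These amounts define the modified $\tau$ and $\ell$. For $a$ of type $H$, the double test $a\bar T$ with lever $e_2$ gives the coefficient of $p_2$.

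\smallskip\noindent\emph{Step 5: type $Q$.}
Let $q$ have type $Q$. Put $Q_v=q\,v\,F\,q\,F\,v^{-1}$, where $v$ is empty or is an even word translating a payload coordinate other than $p_2$ by $1$. The model of $Q_v$ is the identity on the payload.

For $i\neq1$, the error of $q$ in the component $i$ is, up to $\les d(q,i)$, an affine function plus a multiple of $U$. The tests $\iota_iQ_v\bar\iota_i$ bound the sum of its values at the two letters $q$. With $v$ empty and levers satisfying $p_2=0$, this bounds the constant term and all coefficients except those of $p_1$, $p_2$, $p_i$ and $U$. The translation $v$ of $p_1$ gives the coefficient of $p_1$. The levers $\pm e_2$ give those of $p_2$ and $U$, since $U$ is close to $1$ at both. Conjugating the middle word by $T$ and by $\bar T$ gives the coefficient of $p_i$, and replaces the levers $\pm e_2$ when $i=2$. The uncertainty on the points costs $\les\ka^3$ times the largest coefficient, and is absorbed.

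For the first component, let $e$ be the largest of the $|\partial_iU(0)|$, $i\neq2$. By (F1)--(F3) and step 1, the second derivatives of $U$ other than $\partial_2^2U$ are $\les\delta/\ka^3+\ka^4e$. The double tests $Q_v$ show that $U$ takes the same value, up to $\les\delta$, at the two letters $q$. With lever $0$ and $v$ empty, the three values of the control bound $\partial_hU$ and $\partial_cU$. The other words $v$ bound the payload derivatives. We get $e\les\delta/\ka^3+\ka^3e$, hence $e\les\delta/\ka^3$.

The remaining assertions on second derivatives follow, for every occurrence, from (F1), (F3) and the bounds on $\psi$.
\end{proof}

\subsection{The new near-orbit}

From now on we use the coordinates $\psi$ and the modified parameters. The letter $R$, and the factor $\ka^{10}$ in the reduced coordinates, keep the old parameters. The control errors are still $\les\eps$ in $C^1$.

\medskip\noindent\emph{Claim 1. The whole orbit is $\les1$. At the beginning of a selector, the core and $W_L$ are $\les\theta$. At its end, the payload is $\les\ka^4$, and $p_3,p_4\les\theta$.}

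\begin{proof}
The registers of $W_L$ are in the core during the guard that follows a probe. Afterwards they are copied with errors $\les\delta$. This gives the second assertion. In a gate, only core registers are scaled, and their errors are amplified by at most $s^{-2}$. The other registers are only moved. The model of the gate sends data $\les\theta$ to data $\les\theta\ka^{-11}$, and it can only permute $p_3,p_4$ with other core registers. Together with lemma~\ref{l.probe}, this proves the claim.
\end{proof}

In particular the reduced control is always $\les\theta$. We cut the common part into \emph{blocks}: $RI$, the guards, and the words $V^{\pm1}$. Their number does not depend on $K$. We study each block in reduced coordinates, on the convex region where all coordinates are $\les\ka^4$ and, except for $RI$, the core is $\les\theta$. A register has \emph{rank} $j$ if it comes from $W_j$ or one of its copies, rank $1$ if it comes from $b$, and rank $L$ if it comes from the reserve.

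\medskip\noindent\emph{Claim 2. Each block is bi-Lipschitz with constant $\les1$, and has second derivatives $\les1/\theta$. It copies a register of rank $j$ with an error whose first and second derivatives are $\les d_j/\ka^3$ and $\les d_j/(\ka^3\theta)$. For $j=L$ the error itself is $\les\delta/s^2$.}

\begin{proof}
In a block of ordinary letters, conjugate each letter by the scalings accumulated so far. The errors on a register contracted by $\rho$ are multiplied by $1/\rho$. By the choice of the order of a test, their derivatives are still $\les\ka^2$. The same holds for the flag registers in a guard, and for the reduced control.

Apart from these small errors, the only non-linear terms come from $U$, as a function of $p_2$. In a guard the term is $U(p_2)/\theta$ with $p_2\les\theta$. In a double test it is $U(\mathrm{const}+\rho_Lp_2)/\rho_L$. Elsewhere it is $U(p_2)$. In each case it defines a shear with first derivatives $\les1$ and second derivatives $\les1/\theta$. The number of shears does not depend on $K$. So every initial segment of the block satisfies the first assertion. A register that has a rank is never scaled and is never the target of a shear. Its error is thus a sum of errors from proposition~\ref{p.calib}(1), composed with such initial segments.

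For $R$, the model is bi-Lipschitz in reduced coordinates, and the errors in $h,c,p_3,p_4$ are $\les\eps\ka^{-10}$ in $C^2$. In the other components we compare $R$ with $I$, using (F2) and the bounds on $\psi$. The extra factor $\ka^{-10}$ is compensated by the reduction of the control. Claim 1 keeps the images in a ball of radius $\les1$.
\end{proof}

Let $\Phi_t$ be the common part of the $t$-th word $\sigma(a_t')$, written in the new coordinates. It is defined within distance $\theta/s$ of the actual point, and its derivative is $\les1$. Since $s/\theta=\ka^6$, claim 2 gives
\begin{equation}\label{e.gain}
D^2\Phi_t\les\ka^6,\qquad D^2\Phi_t^i\les\ka^3d_j\quad\text{for a register $i$ of rank }j .
\end{equation}
A register of rank $j<L$ has new class $j+1$. By \eqref{e.slow}, these bounds are better than those required in (F1), by a factor $\ka^{1/2}$ at least. Moreover $\Phi_t-S'$ is $\les\delta/s^3$ in $C^1$ in the new core and control components, and $\les\eps/s^2$ in the new buffer.

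Let $\Psi_t$ be the selector in the new coordinates. Write it as $A'_{a_t'}\circ(\id+\widehat E_t)$, with the convention of (F3) for type $Q$.

\medskip\noindent\emph{Claim 3. Let $i$ be a payload register, and $j$ the smallest class it visits in the gate. Then}
\[
\widehat E_t^i\les d_j/s,\qquad D\widehat E_t^i\les d_j/\ka,\qquad D^2\widehat E_t^i\les s^{1/2}d_j .
\]
\emph{For $R$, the derivatives with respect to $h',c'$ get an extra factor $\ka'^{-10}$, as do the components $p_3',p_4'$. For the first spare register and for the new buffer, the three quantities are only $\les\eps/s^2$. For type $Q$, condition (F3) holds with $\beta'=\beta+6\la^2$.}

\smallskip
Here the bounds on values are claimed along the orbit as well as on balls of radius $\les1/\ka'$. For permutation letters, all the bounds hold on balls of radius $\les\ka^4/s$, and $d_j/\ka$ can be replaced by $d_j$.

\begin{proof}
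Passing to the new coordinates divides values by $s$, keeps first derivatives, and multiplies second derivatives by $s$. For affine letters the claim thus follows from proposition~\ref{p.calib}. The exceptions account for the only registers that are scaled by a power of $\ka$.

For type $Q$, let $y(x')$ be the total change of $p_1'$. Up to $\les\delta/\ka^3$ in $C^1$, all occurrences of $U$ in the gate agree with one function $U_0(p_2)$. With $\xi=sp_2'/\ka$, we obtain
\[
y=\frac{\ka^2}{2s^2}\big(U_0(\xi)+U_0(-\xi)-U_0(\la\xi)-U_0(-\la\xi)\big)
\]
up to $\les\delta/s^3$ in $C^1$. The constant and linear terms of $U_0$ cancel, which gives the three displayed inequalities of (F3).

For second derivatives we apply the chain rule to the actual letters. The target is at scale $2s^2/\ka^2$, the input at scale at most $s/\ka$, and the other registers at scale $s$. So a second derivative of the first component of a letter is multiplied by $O(1)$, $O(\ka)$ or $O(\ka^2)$, according to whether it involves the input twice, once or not at all. The four terms $\partial_2^2U$ have weights $\frac12,\frac12,-\frac{\la^2}2,-\frac{\la^2}2$. The input depends on the other variables with relative derivative $\les\delta$. The terms containing a second derivative of an intermediate point are $\les\delta/\ka^2$, or $\les\delta/\ka^3$ in $\partial_2^2y$. Hence $|\partial_2^2y-2|\leq\beta+5\la^2$, and the other second derivatives of $y$ are $\les\delta/\ka^2$.

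In the other components, the expansion of the input costs a factor $1/\ka$ for each derivative. There is one more contribution: after the last letter of type $Q$, the target is expanded again, and the later errors depend on it. We freeze their derivative with respect to the target at one point. This gives a term $v^iy$ with $v^i\les d_j$ (or $\les\eps/s^2$ for the exceptional registers). The remainder $\widehat E^i_t$ satisfies the stated bounds. Finally put $v^1=1$, $\widehat E_t^1=0$ and $u=y\circ(\id+\widehat E_t)^{-1}$. Since $D\widehat E_t^2\les\delta/\ka$, since $\partial_iy\les\delta/(\ka s)$ for $i\neq2$, and since all second derivatives of $\widehat E_t$ are $\les s/\ka$, this change of variables preserves the bounds just obtained. By \eqref{e.slow}, they imply (F3).
\end{proof}

It remains to choose the origin of $W'$. For the gate of $X$, write $x^{W'}-\hat x^{U_5'}=\varphi(x)$, where $\hat x$ is the input and $x=\Psi_t(\hat x)$ the output. By claim 3, $\varphi\les d_1/s$ and $D\varphi\les d_1$. The derivative with respect to $b'$ has an additional factor $\ka^{10}$, and different occurrences agree up to $\les\delta/s$. Let $o$ be the fixed point of $\varphi$ on the subspace $W'$. Its components in $W'_{j+1}$ are $\les d_j/s$, and those in $W_1'$ are $\les\eps/s^2$. We move the origin to $o$, which affects none of the estimates needed below.

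\begin{proof}[Proof of theorem~\ref{t.renorm}]
Let $x_t'$ be the point at the beginning of $\sigma(a_t')$, and let $g_t'=\Psi_t\circ\Phi_t$.

The new core of $\Phi_t(x_t')$ is $\les\theta/s=\ka^{-6}$ by claim 1, and it is close to that of $x_t'$. This gives (P1). Condition (P2) follows from the bounds on $\Phi_t-S'$ and from claim 3. Since $b'\les\ka^{-6}$ along the orbit, the choice of $o$ gives (P3).

For (P4), the two pieces of orbit pass through the same convex regions, on which the blocks are bi-Lipschitz. The gate is bi-Lipschitz with constant $\les\ka'^{-1/10}$ on the convex region concerned. Replacing the maps of one piece by those of the other costs less than $1$, by the estimate of the next paragraph.

Every final segment of $\sigma(a)$ amplifies a small displacement by at most $\delta^{-3}$, including the passage to the new coordinates. If two new itineraries agree for $|i|<j$, then, thanks to the words $I^{10}$, the old itineraries around corresponding letters agree for $|i|<10j$. The two compositions then differ by $\les\delta^{30j-3}$. For the common parts, the same holds with $j=1$ at any two times.

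We can now apply lemma~\ref{l.probe}(i) to the new sequence: some $x'_{t_0}$ is $\les1$. So $\Phi_{t_0}$ is defined on the ball of radius $2/\ka'$, and satisfies the estimates above on it. By the previous paragraph, the trajectories defining any other $\Phi_t$ on that ball stay in the same regions. So every $\Phi_t$ satisfies these estimates, and (F4) holds. By interpolation, the maps $\Phi_t$ agree up to $\delta^2$ in $C^1$ on the new ball $\BB$.

Condition (F1) follows from \eqref{e.gain}, the bounds on $\Phi_t-S'$, and claim 3. In (F2) the common parts cancel, and what remains is bounded by claim 3 and \eqref{e.slow}. Condition (F3) is part of claim 3.
\end{proof}

\section{A system with a bounded orbit}\label{s.orbit}

The guards disturb the exact self-similarity $(\ast)$ slightly. We remove this disturbance along one family of orbits. The high degree $m$ of the guards makes the correction $C^r$.

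\begin{prop}\label{p.orbit}
Let $k$ be large enough in terms of $r$, and take the exact parameters of level $0$. There is a compactly supported $C^r$ diffeomorphism $C$, with $\|C-\id\|_{C^2}\leq\ka^{3000}$, such that the maps $C\circ f_a$ have a bi-infinite orbit in $\BB$.
\end{prop}

\begin{proof}
At level $n$, take the model with exact parameters, the coefficient of $Q$ being the product of the factors $1-\la^2$ of the previous levels. Let $\ka_n$ be its value of $\ka$.

In the coordinates of level $n$, define a map $C_n$ which, at the end of each half-guard, subtracts from $z_k$ the increment that the half-guard has produced. We cut it off smoothly to the region where $c$ is within $1/4$ of its nominal value at that time, the inputs are at most $s/\ka$, and the other coordinates are at most $1/\ka$. The cut-off equals $1$ when these bounds are halved. Since $s/\ka=\theta\ka^5$,
\[
\|C_n-\id\|_{C^r}=O(\ka_n^{5m-105r}).
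\]
The affine map from the coordinates of level $n$ to those of level $0$ has Lipschitz constant at most $1$. Its inverse has Lipschitz constant at most $\prod_{j<n}\ka_j^{-116}\leq\ka_n^{-200N}$. In the coordinates of level $0$, the norm above is therefore $O(\ka_n^{5m-201Nr})$. Choose $m$ with $5m-201Nr>3001$.

The maps $C_n$ have disjoint supports. Indeed, on the support of $C_n$, the coordinate $c$ of each level $j<n$ is near $\ell_0$, while that of level $n$ is near a smaller integer. Hence $C=\id+\sum_n(C_n-\id)$ is a $C^r$ diffeomorphism with the required bound.

Start from one step of the letter $I$ at the origin of level $n+1$. Replace it by the word $\sigma(I)$ of level $n$, applying $C_n$ after each half-guard. Then replace each letter $a$ by $\sigma(a)$ at level $n-1$, and so on down to level $0$. By $(\ast)$ the pieces fit together. If the points of level $j+1$ are $\les1$, then the inputs of the guards of level $j$ are $\les s$, so the cut-off equals $1$, and the points of level $j$ are $\les1$ with uniform constants.

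At the end of a letter of level $0$, consider the highest level $j\leq n$ at which a letter ends. The coordinates $c$ of the successive levels show that only $C_j$ can act, and that it acts exactly when a half-guard ends. Leaving out the last step, we obtain an orbit of the maps $C\circ f_a$ in $\BB$, of length $(\ell_0+1)^{n+1}-1$. We conclude by compactness.
\end{proof}

\section{Proof of the non-closing theorem}

\subsection{The diffeomorphism}

Let $\dim M\geq D$. We use variables $\xi\in\RR$, $\eta\in\RR^{\dim M-D+1}$, $x\in\RR^{D-3}$ and $e\in\RR$. Choose distinct numbers $c_a\in\,]-\frac12,\frac12[$ and a very small $\nu>0$. On the box
\[
\Delta_a=\{|\xi-c_a|\leq2\nu,\ |\eta|\leq2,\ |x|\leq\ka^{-7}\}
\]
put
\[
\mathcal F(\xi,\eta,x)=\big((\xi-c_a)/\nu,\ \nu J_a\eta+(c_a,0,\dots,0),\ C\circ f_a(x)\big).
\]
Here $J_a$ is the identity or a reflection, chosen so that $\mathcal F$ preserves orientation. The boxes are disjoint, and so are their images.

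By the disc theorem~\cite{Pa}, two orientation-preserving embeddings of a finite disjoint union of closed balls into a connected manifold of the same dimension, at least $2$, differ by a compactly supported diffeomorphism. So $\mathcal F$ extends to an embedding of a large ball $\Omega_0$ into its interior.

Let $\Delta_a'$ be the box $\Delta_a$ with its three radii multiplied by $3/4$. Let $\chi\colon\Omega_0\to[0,1]$ be smooth, equal to $0$ near the $\Delta_a'$ and to $1$ outside the $\Delta_a$. Let $\alpha$ be an increasing diffeomorphism of $\RR$ with $\alpha(e)=\nu e$ for $|e|\leq\frac13$, $\alpha(\frac12)\geq1$, and $\alpha([-1,4])\subset[-\frac12,2]$. The map
\[
f(y,e)=\big(\mathcal F(y),\ \alpha(e)+\chi(y)\big)
\]
embeds $\Omega=\Omega_0\times[-1,4]$ into its interior. We place $\Omega$ in a chart of $M$ and extend $f$ to a $C^r$ diffeomorphism, again by the disc theorem. Let $O=\mathrm{Int}(\Omega)\cap\{|e|<\frac14\}$.

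The orbit given by proposition~\ref{p.orbit} lifts to an orbit of $f$ in $\bigcup_a\Delta_a'\times\{0\}$. Its closure contains a minimal set. So $O$ contains a recurrent point.

\subsection{Absence of periodic orbits}

Let $g$ be $C^2$-close to $f$, and assume that a periodic orbit of $g$ meets $O$. It stays in $\Omega\cap\{e>-\frac14\}$. If it left the boxes $\Delta_a$, it would enter the forward invariant set $\Omega\cap\{e\geq\frac12\}$ and never return to $O$. So it has an itinerary $(a_t)$. Its components $x_t$ satisfy (P1)--(P4) with $\beta=0$, and \emph{all} the errors $e_t^i$ are at most $\delta$.

Lemma~\ref{l.core} applies. Since all the errors are this small, the proof of lemma~\ref{l.probe}(i) locates the whole payload within $\les\theta$ during a probe. Following the orbit forwards, as in lemma~\ref{l.probe}(iii) and claim 1, and then through $R$, we get $|x_t|\les1$ for all $t$. The orbit therefore stays in the boxes $\Delta_a'$, with $|e|<\frac14$.

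Near this compact region, $f$ is a product. Extend each map $C\circ f_a$ from $\{|x|\leq\ka^{-7}\}$ to a diffeomorphism which is linear outside a compact set, and cut off $g-f$ outside a neighbourhood of the region. Proposition~\ref{p.graph} below, with $(\eta,e)$ as contracted variable, provides maps $g_t$ such that $x_{t+1}=g_t(x_t)$. They satisfy (F4), and they are as $C^2$-close to $C\circ f_{a_t}$ as we wish.

Since $\|C-\id\|_{C^2}\leq\ka^{3000}$, the errors $E_t=A_{a_t}^{-1}\circ g_t-S$ have $C^2$ norm at most $\delta$ on $\BB$. So (F1)--(F3) hold, with $u_t=p_2^2$ and $v_t=e_1$. We have obtained a near-orbit, and this contradicts corollary~\ref{c.none}. The required closeness of $g$ to $f$ does not depend on the periodic orbit. Theorem~\ref{t.main} is proved. \qed

\appendix
\section{Invariant graphs}

We have used the following form of the persistence of normally hyperbolic laminations.

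\begin{prop}\label{p.graph}
Let $\phi_a$ be finitely many $C^2$ diffeomorphisms of $\RR^n$, linear outside a compact set, and let $\zeta>0$. Let $\nu$ be small enough, and let $G_a$ be maps that are sufficiently close, in the uniform $C^2$ norm, to
\[
(\xi,\eta,x)\longmapsto\big((\xi-c_a)/\nu,\ \nu J_a\eta+\eta_a,\ \phi_a(x)\big),
\]
where the $J_a$ are linear isometries. Then for every sequence $(a_t)$ there is a unique uniformly bounded sequence of graphs over $\RR^n$ such that $G_{a_t}$ maps each graph onto the next. These graphs contain every orbit along which $(\xi,\eta)$ is bounded. The induced maps $g_t$ of $\RR^n$ are $\zeta$-close to $\phi_{a_t}$ in $C^2$. If $a_{t+i}=a_{t'+i}$ for $|i|<j$, with $j\geq1$, then $|g_t-g_{t'}|\leq\zeta^j$.
\end{prop}

\begin{proof}
Everything except the last assertion is the graph transform theorem of~\cite[\S6]{HPS}, since the product system is $2$-normally hyperbolic for small $\nu$.

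For the last assertion, take the points of the two graphs over the same $x$, and let $\Delta_i$ be the difference of their $i$-th iterates. Choose $\omega\leq\zeta$ much smaller than the inverses of the Lipschitz constants of the $\phi_a^{\pm1}$, and take $\nu\ll\omega$. Let $\Sigma$ be the maximum of $\omega^{|i|}|\Delta_i|$ over $|i|<j$. We estimate the $\xi$-components backwards from time $j-1$, the $\eta$-components forwards from time $1-j$, and the $x$-components outwards from time $0$. This gives $\Sigma\leq O(\omega^{j-1})+\Sigma/2$. So the graphs differ by $O(\omega^{j-1})$. The $x$-component of $G_a$ depends on $(\xi,\eta)$ with an arbitrarily small Lipschitz constant, and the assertion follows.
\end{proof}

\end{document}
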